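\documentclass[10pt,twocolumn,twoside]{IEEEtran}
\usepackage{amsmath,amssymb,enumitem,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\cp}{\operatorname{cp}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{A Precise Analysis of the Lov\'asz Number of Random Cayley Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotic Lov\'asz number of dense random Cayley graphs. For a random circulant graph with $n$ vertices and edge density $1/2$, we show that it is $(1+o(1))\sqrt n$, in probability and in expectation. This proves a conjecture of Bandeira, B{\l}asiok, Dmitriev, Faure, Kireeva and Kunisky. At every fixed density $p$ the Lov\'asz number is asymptotic to $\kappa(p)\sqrt n$, where $\kappa(p)$ is obtained by solving one scalar Gaussian equation. For groups whose commuting probability tends to zero, such as the symmetric groups, the same formula holds with the semicircle law in place of the Gaussian law. For every finite group we show that the order is $\sqrt n$, with no logarithmic loss. The proof uses a group algebra analogue of the Gaussian equivalence principle for random feature models.
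\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be a finite group with $n$ elements and identity $e$. Split $\Gamma\setminus\{e\}$ into the \emph{classes} $\{g,g^{-1}\}$. A \emph{random set of density $p$} is the union of a family of classes, each kept independently with probability $p$. Such a set $S$ defines a random Cayley graph $G$ on $\Gamma$, in which $g\sim h$ when $g^{-1}h\in S$. For $\Gamma=\mathbb Z_n$, this is a random circulant graph.

We study the Lov\'asz number \cite{lovasz}
\begin{equation}\label{eq:theta}
\vartheta(G)=\max\Big\{\sum_{g,h}Q_{gh}:
\begin{array}{l}Q\succeq0,\ \operatorname{tr}Q=1,\\ Q_{gh}=0\text{ if }g\sim h\end{array}\Big\},
\end{equation}
the standard semidefinite bound on the independence number and the Shannon capacity. For circulant graphs with $p=1/2$, it was shown in \cite{circ} that
\begin{equation}\label{eq:known}
\sqrt n\le\E\,\vartheta(G)\le C\sqrt{n\log\log n},
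\end{equation}
and it was conjectured that
\begin{equation}\label{eq:conj}
\E\,\vartheta(G)=(1+o(1))\sqrt n .
\end{equation}
The conjecture is also recorded in the problem list \cite{open}. One difficulty is the scarcity of randomness: an $n\times n$ matrix is generated from about $n/2$ random bits.

\subsection{Main Contribution}

We prove \eqref{eq:conj} as a special case of a formula that covers all fixed densities and two large families of groups. The formula states that $\vartheta(G)/\sqrt n$ converges to
\begin{equation}\label{eq:kappa}
\kappa(p)=\sqrt{\frac{\E(\xi-t)_+}{\E(\xi+t)_+}},\quad\text{where }\ \E[\xi(\xi+t)_+]=p .
\end{equation}
Here $\xi$ is Gaussian for cyclic groups and most other abelian groups, and it is semicircular for groups that are far from abelian. In both cases $\kappa(1/2)=1$. We also prove that $\E\,\vartheta(G)$ has order $\sqrt n$ for every finite group.

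Our approach has parallels with the analysis of random feature models by Dhifallah and Lu \cite{DL}. They replace a nonlinear activation by three terms: a constant, a linear term, and independent Gaussian noise. They treat the mean direction as a separate scalar variable, and they reduce the resulting convex program to a scalar problem. We apply a similar decomposition to a shifted ReLU acting on the \emph{eigenvalues} of a candidate solution of \eqref{eq:theta}. The separate scalar is the weight of the all-ones matrix, which carries the objective value.

Two steps are done differently. The equivalence is a hypothesis in \cite{DL}, and we prove the version that we need. The Gaussian problem in \cite{DL} is solved by the convex Gaussian min-max theorem. We solve ours by an explicit iteration, and we obtain the matching bound from the complement graph.

\subsection{Related Work}

The bounds \eqref{eq:known} are the best that we know for circulant graphs. They rely on the restricted isometry property of subsampled Fourier matrices. Matolcsi and Ruzsa \cite{MR} had estimated the same linear program for random subsets of abelian groups, up to logarithmic factors.

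For the Erd\H{o}s--R\'enyi graph $G(n,1/2)$, the order $\sqrt n$ is due to Juh\'asz \cite{juhasz}. Potechin and Xu \cite{PX} recently proved that the leading constant is $1$. Their witness is a nonnegative function of an iteratively built sum of graph matrices, and it is the closest precedent for our certificate. Their theorem concerns independent edges and does not apply to Cayley graphs.

Gaussian equivalence for learning problems was developed in \cite{goldt,HL}, among other works. It has also been used to locate the threshold of another random semidefinite program, ellipsoid fitting \cite{MW,KS}.

Several ingredients of our proof have precedents. Removing the linear part of a nonlinearity before iterating is the device behind orthogonal approximate message passing \cite{MP,DLS}. Tree expansions of such iterations appear in \cite{BLM,JP}. Vanishing contractions are the usual criterion for normality of multilinear forms \cite{NP}. Our last step, which makes an approximate certificate exact, combines iterated truncation \cite{dLKK,HM} with the use of fresh samples at each stage, as in the golfing scheme \cite{gross}.

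Section~\ref{sec:results} states the assumptions and the theorems, and Section~\ref{sec:num} evaluates the constants. Section~\ref{sec:tech} derives the theorems from a sequence of lemmas and propositions. Section~\ref{sec:concl} concludes, and the deferred proofs are in Section~\ref{sec:app}.

\section{Precise Asymptotic Analysis}\label{sec:results}

\subsection{Technical Assumptions}

We consider a sequence of groups with $n=|\Gamma|\to\infty$. Let $\cp(\Gamma)$ be the probability that two independent uniform elements commute. It equals the number of conjugacy classes divided by $n$.
\begin{enumerate}[label=A.\arabic*]
\item\label{as:p} The density $p\in(0,1)$ is fixed. We write $q=1-p$.
\item\label{as:g} One of the following holds along the sequence.
\begin{itemize}
\item[(1)] \emph{Gaussian case.} The groups are abelian, and the number of squares $|\{g^2:g\in\Gamma\}|$ either equals $1$ or tends to infinity. Then $\xi$ denotes a standard Gaussian variable.
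\item[(2)] \emph{Semicircular case.} We have $\cp(\Gamma)\to0$. Then $\xi$ denotes a variable with density $\sqrt{4-z^2}/(2\pi)$ on $[-2,2]$.
\end{itemize}
\end{enumerate}

\begin{remark}
The first case contains the cyclic groups, the abelian groups of odd order, and $\mathbb Z_2^d$. The second contains the symmetric groups. It also contains every sequence in which the least dimension of a nontrivial irreducible representation diverges. Dihedral groups and $\mathbb Z_4\times\mathbb Z_2^d$ belong to neither case.
\end{remark}

\subsection{The Gaussian Equivalence}\label{sec:ge}

Let $t=t(p)$ solve the equation in \eqref{eq:kappa}, and put $\sigma(z)=(z+t)_+$. Let $P_d$ be the monic orthogonal polynomials of $\xi$, and let $h_d=\E P_d(\xi)^2$. These are Hermite polynomials with $h_d=d!$ in the Gaussian case, and Chebyshev polynomials of the second kind with $h_d=1$ in the semicircular case. Expand
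\begin{equation}\label{eq:expand}
\sigma(z)=\mu_0+\mu_1z+\sum_{d\ge2}f_dP_d(z),\quad \mu_\star^2=\sum_{d\ge2}f_d^2h_d .
\end{equation}
The choice of $t$ means that $\mu_1=p$.

The role of \eqref{eq:expand} is as follows. We apply $\sigma$ to a random element of the group algebra, which produces a positive semidefinite matrix. Deleting the entries on the edges of $G$ perturbs the nonlinear part of this matrix. The perturbation behaves like fresh noise, even though the matrix was itself built from $G$. We arrange that this noise, together with the noise from the all-ones direction, reproduces the linear term of \eqref{eq:expand}. Proposition~\ref{prop:wick} is the precise form of the equivalence.

\subsection{Precise Analysis of the Lov\'asz Number}

\begin{theorem}\label{thm:main}
Under Assumptions \ref{as:p} and \ref{as:g},
\[
\frac{\vartheta(G)}{\sqrt n}\longrightarrow\kappa(p)
\]
in probability and in $L^1$, with $\kappa(p)$ given by \eqref{eq:kappa}.
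\end{theorem}

The order of magnitude requires no assumption on the group.

\begin{theorem}\label{thm:order}
For every finite group of order $n$ and every $p\in(0,1)$,
\[
\frac{(1-p)^{3/2}}{34}\sqrt n\le\E\,\vartheta(G)\le\big(\E\,\vartheta(G)^2\big)^{1/2}\le\frac{34}{p^{3/2}}\sqrt n .
\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:tech}.

\subsection{Application I: Circulant Graphs}

The group $\mathbb Z_n$ has at least $n/2$ squares, so the Gaussian case applies for all $n$, prime or not. Let $\Phi$ be the standard Gaussian distribution function. Integration by parts gives $t=\Phi^{-1}(p)$, and hence
\[
\frac{\E\,\vartheta(G)}{\sqrt n}\longrightarrow\sqrt{\frac{\Phi'(t)-(1-p)t}{\Phi'(t)+pt}} .
\]
At $p=1/2$ we have $t=0$, which proves \eqref{eq:conj}.

\subsection{Application II: Non-Abelian Groups}

In the semicircular case, $t\in(-2,2)$ is determined by
\[
\frac1{6\pi}\int_{-2}^t(4-z^2)^{3/2}\,dz=p .
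\]
Again $t=0$ at $p=1/2$. For example, a random Cayley graph of density $1/2$ on the symmetric group $S_d$ has Lov\'asz number $(1+o(1))\sqrt{d!}$ with probability tending to one.

\section{Numerical Values}\label{sec:num}

The table gives rounded values of \eqref{eq:kappa}. They are evaluations of the formula, not simulations. Densities above $1/2$ follow from $\kappa(p)\kappa(1-p)=1$.
\begin{center}
\begin{tabular}{c|ccc}
$p$ & $0.1$ & $0.25$ & $0.5$\\ \hline
Gaussian case & $5.30$ & $2.35$ & $1$\\
Semicircular case & $4.34$ & $2.13$ & $1$
\end{tabular}
\end{center}
The two cases agree at $p=1/2$ but not in general. As $p\to0$, we have $\kappa(p)^2\sim2\log(1/p)/p$ in the Gaussian case and $\kappa(p)^2\sim4/p$ in the semicircular case.

\section{Technical Details: Analysis of the Semidefinite Program}\label{sec:tech}

\subsection{Technical Tool: The Group Algebra}

We identify $x=\sum_gx(g)g\in\mathbb R\Gamma$ with the matrix $(x(g^{-1}h))_{g,h}$. This identification respects products. The adjoint is $x^*(g)=x(g^{-1})$ and the normalized trace is $\tau(x)=x(e)$. We write
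\[
\norm x_2^2=\tau(x^*x)=\sum_gx(g)^2 .
\]
A function of a self-adjoint $x$ is a polynomial in $x$, so it stays in $\mathbb R\Gamma$. Scalars are identified with multiples of $e$.

The sum $s(x)=\sum_gx(g)$ is the eigenvalue of $x$ on constant vectors. Thus $x\succeq y$ implies $s(x)\ge s(y)$. The all-ones direction is
\[
u=n^{-1/2}\sum_gg,\qquad u\succeq0,\quad\norm u_2=1,\quad s(u)=\sqrt n .
\]
If a nonzero $x\succeq0$ vanishes on $S$, then $Q=x/(n\tau(x))$ is feasible in \eqref{eq:theta}. Therefore
\begin{equation}\label{eq:cert}
\vartheta(G)\ge s(x)/\tau(x).
\end{equation}
Cayley graphs are vertex-transitive, so \cite[Theorem 8]{lovasz} gives
\begin{equation}\label{eq:dual}
\vartheta(G)\,\vartheta(\overline G)=n .
\end{equation}
The complement $\overline G$ is a random Cayley graph of density $q$. It will therefore suffice to prove a lower bound at every density.

For random elements, put $\ip xy=\E\,\tau(x^*y)$. We write $x\simeq y$ when $\E\norm{x-y}_2^2\to0$. Constants denoted by $C$ may depend on $p$ and on the trees and coefficients involved, but not on $\Gamma$.

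\subsection{Construction of the Certificate}

\subsubsection{Tree Variables}

Let $A=\Gamma\setminus(S\cup\{e\})$, a random set of density $q$. For $g\ne e$ put
\[
m_g=\frac{\mathbf 1_A(g)-q}{\sqrt{pq}},
\]
and put $m_e=0$. There is one variable per class. These variables are independent, with mean $0$ and variance $1$. Define the operator $(Mx)(g)=m_gx(g)$.

A \emph{tree} is a finite rooted tree with ordered children, in which no vertex has exactly one child. Its root is $o$, and $L=L(T)$ is its number of leaves. The one-vertex tree is $\bullet$. For $d\ge2$, the tree $[T_1,\dots,T_d]$ has a root with subtrees $T_1,\dots,T_d$.

A \emph{flow} on $T$ is a labeling $\phi$ of its vertices by elements of $\Gamma$, such that each internal vertex carries the ordered product of the labels of its children. The leaf labels are arbitrary, so there are $n^L$ flows. Let $K_T$ be the array, with one index in $\Gamma$ per vertex, that equals $n^{-L/2}$ on flows and $0$ elsewhere. Its Euclidean norm is $1$.

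\begin{lemma}[Flow Counting]\label{lem:flow}
\begin{enumerate}[label=(\alph*)]
\item In a uniformly random flow, the labels are uniform and pairwise independent.
\item Split the vertices of $T$ into two nonempty sets, and view $K_T$ as a matrix accordingly. Its operator norm is at most $n^{-1/2}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{pf:flow}. A flow is \emph{proper} if its labels differ from $e$ and lie in distinct classes. Define
\begin{align*}
V_T&=n^{-L/2}\sum_{\phi\text{ proper}}\Big(\prod_{v\ne o}m_{\phi(v)}\Big)\phi(o),\\
X_T&=MV_T=n^{-L/2}\sum_{\phi\text{ proper}}\Big(\prod_{v}m_{\phi(v)}\Big)\phi(o).
\end{align*}
Taking adjoints replaces $T$ by its mirror image. A \emph{tree sum} is a finite combination $\sum_Tc_TX_T$ whose real coefficients do not depend on $n$ and are invariant under mirror reflection. Tree sums are self-adjoint.

The \emph{disjoint product} $Y_1\diamond\dots\diamond Y_d$ is obtained by expanding $Y_1\cdots Y_d$ and deleting every term in which two factors use the variable of the same class. We write $Y^{\diamond d}$ when all the factors equal $Y$.

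\begin{lemma}[Masking]\label{lem:mask}
For all trees, $\ip{X_T}{X_{T'}}=\ip{V_T}{V_{T'}}$. Moreover, $V_\bullet\simeq u$, and for $d\ge2$,
\[
V_{[T_1,\dots,T_d]}\simeq X_{T_1}\diamond\dots\diamond X_{T_d}.
\]
\end{lemma}

The proof is in Appendix~\ref{pf:mask}. The restriction $d\ge2$ is the reason for removing the linear term in \eqref{eq:expand}.

\subsubsection{Gaussian Equivalence}

\begin{proposition}[Gaussian Equivalence]\label{prop:wick}
Assume \ref{as:p} and \ref{as:g}. Let $Y_1,\dots,Y_r$ be tree sums. Divide $\{1,\dots,r\}$ into consecutive intervals, and let $W_1,\dots,W_\ell$ be the disjoint products over these intervals. Then
\begin{equation}\label{eq:wick}
\E\,\tau(W_1\cdots W_\ell)=\sum_\pi\prod_{\{i,j\}\in\pi}\ip{Y_i}{Y_j}+o(1).
\end{equation}
In the Gaussian case, $\pi$ runs over the pairings of $\{1,\dots,r\}$ with no pair inside an interval. In the semicircular case, it runs over the noncrossing ones among them.
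\end{proposition}

The proof is in Appendix~\ref{pf:wick}. For intervals of lengths $d_1,\dots,d_\ell$, the number of pairings in \eqref{eq:wick} equals $\E\prod_jP_{d_j}(\xi)$. This is the classical linearization formula for Hermite and Chebyshev polynomials \cite{janson,SCV}. Hence, if $X$ is a tree sum with $\ip XX\to1$, then
\begin{equation}\label{eq:lin}
\E\,\tau\big(X^{\diamond d_1}\cdots X^{\diamond d_\ell}\big)\to\E\prod_jP_{d_j}(\xi).
\end{equation}

We draw three consequences. First, taking all $d_j=1$ shows that the mean spectral distribution of $X$ converges in moments to the law of $\xi$. That law is determined by its moments. So for every continuous $f$ of polynomial growth,
\begin{equation}\label{eq:law}
\E\,\tau(f(X))\to\E f(\xi).
\end{equation}
Second, expanding $\E\,\tau\big((X^{\diamond d}-P_d(X))^2\big)$ and applying \eqref{eq:lin} to each term gives the limit $\E(P_d(\xi)-P_d(\xi))^2=0$. Thus
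\begin{equation}\label{eq:poly}
X^{\diamond d}\simeq P_d(X).
\end{equation}
Third, \eqref{eq:wick} with two intervals gives, for any tree sums $X$ and $Y$,
\begin{equation}\label{eq:cov}
\ip{X^{\diamond d}}{Y^{\diamond d'}}=\mathbf 1_{\{d=d'\}}\,h_d\,\ip XY^d+o(1).
\end{equation}

\subsubsection{Solving the Scalar Problem}

\begin{lemma}[Scalar Identities]\label{lem:scalar}
The solution $t(p)$ exists, is unique, and lies in the interior of the support of $\xi$. The function $\kappa$ is positive and continuous, and $\kappa(p)\kappa(1-p)=1$. With $a=\mu_0\kappa(p)$,
\begin{equation}\label{eq:scalar}
a^2+\mu_\star^2=pq,\qquad\sum_{d\ge2}d\,f_d^2h_d\le pq .
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{pf:scalar}. The equality in \eqref{eq:scalar} balances the variance of the noise against the linear term. The inequality makes the iteration behind the next result converge.

\begin{proposition}[Approximate Certificate]\label{prop:approx}
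Assume \ref{as:p} and \ref{as:g}, and fix $\epsilon>0$. There are self-adjoint $x,z\in\mathbb R\Gamma$, depending only on $A$, such that $x$ is supported on $A\cup\{e\}$ and
\[
\tau(x)=\mu_0,\qquad z\succeq au,\qquad\limsup_{n\to\infty}\E\norm{x-z}_2^2\le\epsilon^2 .
\]
\end{proposition}

The proof is in Appendix~\ref{pf:approx}.

\subsubsection{Making the Certificate Exact}

An error that is small in $\norm\cdot_2$ can still have large eigenvalues. The next lemma removes such an error with a few additional non-edges. It holds in every finite group.

\begin{lemma}[Domination]\label{lem:dom}
Let $y\in\mathbb R\Gamma$ be fixed and self-adjoint, and let $B$ be a random set of density $\delta\in(0,1]$. There is a self-adjoint $w=w(B)$, supported on $B\cup\{e\}$, with
\[
w\succeq y,\qquad\big(\E\norm w_2^2\big)^{1/2}\le34\,\delta^{-3/2}\norm y_2 .
\]
\end{lemma}

The proof is in Appendix~\ref{pf:dom}.

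\subsubsection{Proof of Theorem~\ref{thm:order}}

Apply Lemma~\ref{lem:dom} with $y=u$ and $B=S$. The resulting $w$ is positive semidefinite and vanishes on the connection set of $\overline G$. It satisfies $s(w)\ge\sqrt n$ and $\tau(w)\le\norm w_2$. By \eqref{eq:cert} and \eqref{eq:dual},
\[
\vartheta(G)=n/\vartheta(\overline G)\le\sqrt n\,\norm w_2 .
\]
This gives the upper bound. By Jensen's inequality, $\E\,\vartheta(G)\ge n/\E\,\vartheta(\overline G)$. The lower bound now follows from the upper bound at density $q$. \hfill$\blacksquare$

\subsubsection{Proof of Theorem~\ref{thm:main}}

Fix $p'\in(p,1)$, and define $\delta$ by $p=p'(1-\delta)$. We can generate $A$ as $A'\cup B$, where $A'$ and $B$ are independent random sets of densities $1-p'$ and $\delta$. Let $a'$ and $\mu_0'$ be the constants at edge density $p'$.

Proposition~\ref{prop:approx}, applied to $A'$, gives $x$ and $z$. Conditionally on $A'$, apply Lemma~\ref{lem:dom} to $y=z-x$ and $B$. Then $x+w$ is supported on $A\cup\{e\}$, and $x+w\succeq z\succeq a'u$. By \eqref{eq:cert},
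\[
\frac{\vartheta(G)}{\sqrt n}\ge\frac{a'}{\mu_0'+\norm w_2},\qquad\limsup_n\E\norm w_2^2\le\frac{34^2\epsilon^2}{\delta^3}.
\]
Here $\epsilon$ is arbitrary and $a'/\mu_0'=\kappa(p')$. Markov's inequality shows that, for every $\eta>0$,
\[
\mathbb P\big(\vartheta(G)/\sqrt n<\kappa(p')-\eta\big)\to0 .
\]
By continuity, the same holds with $\kappa(p)$ in place of $\kappa(p')$.

Apply this bound to $\overline G$. By \eqref{eq:dual} and $\kappa(p)\kappa(q)=1$, it becomes the matching upper bound for $G$. This proves convergence in probability. By Theorem~\ref{thm:order}, $\vartheta(G)/\sqrt n$ is bounded in $L^2$, so it also converges in $L^1$. \hfill$\blacksquare$

\section{Conclusion}\label{sec:concl}

We proved the conjectured asymptotics of the Lov\'asz number of random circulant graphs, and extended them to all fixed densities and to a broad family of groups. Within this family, the group affects the limit only through the law of one scalar variable. For groups outside Assumption~\ref{as:g}, we determined the order of magnitude but not the constant. Densities that tend to zero with $n$ are also not covered by our exact formula.

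\section{Appendix: Technical Details}\label{sec:app}

\subsection{Proof of Lemma~\ref{lem:flow}: Flow Counting}\label{pf:flow}

\emph{(a)} Each label is the ordered product of the leaf labels below it, so it is uniform. Let $v\ne v'$. No vertex has exactly one child, so one of the two, say $v$, has a leaf below it that is not below $v'$. Given all the other leaf labels, $\phi(v')$ is fixed and $\phi(v)$ is uniform.

\emph{(b)} Here $T\ne\bullet$. Form a multigraph $H$ by merging all leaves of $T$ into one node $\infty$ and adding an edge from $o$ to $\infty$. The edges of $H$ correspond to the vertices of $T$: the root corresponds to the added edge, and any other vertex to the edge above it. At each node other than $\infty$, the flow equation determines any one incident label from the others.

Let $\rk(I)$ be the size of a maximal forest in an edge set $I$. Suppose that the labels outside $I$ are given. Choose a maximal forest in $I$ and root each of its components, at $\infty$ when possible. Assign labels to the other $|I|-\rk(I)$ edges of $I$. The labels on the forest are then determined one at a time, by removing pendant nodes that are not roots. So there are at most $n^{|I|-\rk(I)}$ completions to a flow.

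The graph $H$ has no loops. Deleting $\infty$ leaves the tree of internal vertices. Deleting any other node leaves pieces that are each attached to $\infty$. Hence $H$ has no cut node, and its cycle matroid is connected \cite[Ch.~4]{oxley}. This means that every split of its edge set $\mathcal E$ into nonempty sets $I,I'$ satisfies
\[
\rk(I)+\rk(I')\ge\rk(\mathcal E)+1 .
\]
Now $\rk(\mathcal E)$ is the number of internal vertices of $T$, so $|\mathcal E|-\rk(\mathcal E)=L$. The largest number of nonzero entries in a row, times the largest number in a column, is therefore at most $n^{L-1}$. The Schur test bounds the operator norm by $n^{-L/2}n^{(L-1)/2}=n^{-1/2}$. \hfill$\blacksquare$

\subsection{Proof of Lemma~\ref{lem:mask}: Masking}\label{pf:mask}

By properness, $V_T(e)=0$, and $V_T(g)$ does not involve $m_g$. Hence
\[
\E[m_g^2V_T(g)V_{T'}(g)]=\E[V_T(g)V_{T'}(g)],
\]
and summing over $g$ gives the first claim. The second holds because $V_\bullet=u-n^{-1/2}e$.

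Let $T=[T_1,\dots,T_d]$. The disjoint product is given by the formula for $V_T$, with the sum extended to all flows whose non-root labels differ from $e$ and lie in distinct classes. In each additional flow, $\phi(o)$ equals $e$ or lies in the class of another label. By Lemma~\ref{lem:flow}(a), there are at most $Cn^{L-1}$ such flows.

Products of the $m_g$ over distinct sets of classes are orthonormal. Each set of classes arises from at most $C$ flows, because it leaves at most $C$ choices for the leaf labels. The difference therefore has $\E\norm\cdot_2^2\le Cn^{-L}n^{L-1}\to0$. \hfill$\blacksquare$

\subsection{Proof of Proposition~\ref{prop:wick}: Gaussian Equivalence}\label{pf:wick}

We use the following inequality. Consider a product of nonnegative arrays, summed over all indices. Suppose that each index occurs in at least two arrays and at most once in each. Then
\begin{equation}\label{eq:net}
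\sum\prod_iK_i\le\prod_i\norm{K_i},
\end{equation}
where the norms are Euclidean. To see this, sum over one index at a time and apply the Cauchy--Schwarz inequality.

\emph{Step 1: whole trees pair up.} Expand each $Y_i$ into trees $T_i$ and proper flows. Partition the vertices of all $r$ trees according to the classes of their labels. There are at most $C$ possible partitions. A part contains at most one vertex of each tree. The expectation of the product of the variables $m_g$ is bounded by $C$, and it vanishes if some part is a singleton.

Fix a partition without singletons. Labels in one part are equal up to inversion. There are at most $C$ choices of inversions, and inverting an index does not change any norm. Drop the properness conditions and the constraint imposed by $\tau$. The absolute contribution is then at most $C$ times a sum of the form \eqref{eq:net} in the arrays $K_{T_i}$. It is $O(n^{-1/2})$ in each of the following situations.
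\begin{enumerate}[label=(\roman*)]
\item Some part has $b\ge3$ vertices. Fix the value of its index. By Lemma~\ref{lem:flow}(a), each of the $b$ resulting slices has norm $n^{-1/2}$. Applying \eqref{eq:net} and summing over the fixed value gives $n^{1-b/2}\le n^{-1/2}$.
\item All parts have two vertices, and some tree shares a nonempty proper subset of its vertices with one other tree. Sum first over the indices shared by these two trees. By Lemma~\ref{lem:flow}(b), the resulting array has norm at most $n^{-1/2}$. Then apply \eqref{eq:net}.
\end{enumerate}

In every remaining partition, the trees are matched by a pairing $\pi$. Paired flows have the same set of classes, and different pairs have disjoint sets. The expectation of the product of the variables is then $1$. The disjoint products forbid pairs inside an interval.

We may now drop the disjointness between different pairs. The added configurations have a part with at least four vertices, so they are negligible by (i). Put $R_{ij}(g,h)=\E[Y_i(g)Y_j(h)]$. Up to $O(n^{-1/2})$, the left side of \eqref{eq:wick} equals
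\begin{equation}\label{eq:pairs}
\sum_\pi\ \sum_{g_1\cdots g_r=e}\ \prod_{\{i<j\}\in\pi}R_{ij}(g_i,g_j),
\end{equation}
where $\pi$ runs over the pairings with no pair inside an interval.

\emph{Step 2: covariance bounds.} Let $T,T'$ have $L,L'$ leaves. The quantity $\E[X_T(g)X_{T'}(h)]$ is $n^{-(L+L')/2}$ times the number of pairs of proper flows with the same set of classes and with root labels $g$ and $h$. Either flow determines the other up to $C$ choices. By Lemma~\ref{lem:flow}(a), the number of pairs is at most $Cn^{\min(L,L')-1}$.

If $h\notin\{g,g^{-1}\}$, each flow must also have a non-root label in the class of the root of the other flow. Pairwise independence then improves the count to $Cn^{\min(L,L')-2}$.

Split $R_{ij}=R^-+R^++R^0$. Here $R^-$ is the restriction to $h=g^{-1}$, $R^+$ is the restriction to $h=g\ne g^{-1}$, and $R^0$ is the rest. We have shown that
\[
|R^\pm|\le C/n,\qquad|R^0|\le C/n^2 .
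\]
Moreover, $\sum_gR^-(g,g^{-1})=\ip{Y_i}{Y_j}$.

\emph{Step 3: evaluation.} Insert this splitting in \eqref{eq:pairs}. Each resulting term is bounded by $C$ times the probability that a word in independent uniform letters equals $e$. A factor $R^0$ contributes two different letters, a factor $R^+$ contributes $g$ and $g$, and a factor $R^-$ contributes $g$ and $g^{-1}$.

If a factor $R^0$ is present, some letter occurs only once. The probability is then $1/n$.

Suppose that a factor $R^+$ is present. Given the other letters, the equation has the form $gbg=c$, that is, $(gb)^2=cb$. Its probability is at most $\rho/n$, where $\rho$ is the largest number of square roots of an element. In an abelian group, $n/\rho$ is the number of squares. So in the Gaussian case either $\rho/n\to0$, or every element equals its inverse and $R^+=0$.

In any group, the Frobenius--Schur formula \cite[Ch.~4]{isaacs} expresses the number of square roots of $c$ as $\sum_\chi\nu_\chi\chi(c)$. The sum is over the irreducible characters, and $|\nu_\chi|\le1$. Hence
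\[
\rho\le\sum_\chi\chi(e)\le n\sqrt{\cp(\Gamma)},
\]
and $\rho/n\to0$ in the semicircular case.

It remains to consider the terms with only factors $R^-$. If $\Gamma$ is abelian or $\pi$ is noncrossing, the word is identically $e$. The term then equals $\prod\ip{Y_i}{Y_j}$.

Suppose that $\pi$ has a crossing. Given the letters of the other pairs, the equation reads
\[
b_0\,g\,b_1hb_2\,g^{-1}\,b_3h^{-1}b_4=e .
\]
For fixed $h$, it prescribes the conjugate of $b_1hb_2$ by $g$. The number of solutions $g$ is at most the order of the centralizer of $b_1hb_2$. This element is uniform when $h$ is, so the probability is at most $\cp(\Gamma)$. It tends to zero in the semicircular case, and \eqref{eq:wick} follows. \hfill$\blacksquare$

\subsection{Proof of Lemma~\ref{lem:scalar}: Scalar Identities}\label{pf:scalar}

Let $J(t)=\E[\xi(\xi+t)_+]$. Its derivative $\E[\xi\mathbf 1_{\{\xi>-t\}}]$ is positive in the interior of the support, and $J$ tends to $0$ at the left end. Symmetry of $\xi$ gives
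\[
J(t)+J(-t)=\E[\xi(\xi+t)]=1 .
\]
So $t(p)$ is well defined and continuous, and $t(1-p)=-t(p)$. The claims about $\kappa$ follow from \eqref{eq:kappa}.

By symmetry, $\E(\xi-t)_+=\mu_0-t$, so $a^2=\mu_0(\mu_0-t)$. Also $\E\sigma(\xi)^2=\E[\sigma(\xi)(\xi+t)]=p+t\mu_0$. Therefore
\[
\mu_\star^2=p+t\mu_0-\mu_0^2-p^2=pq-a^2 .
\]

For the inequality, put $f_1=p$. It suffices to show that $\sum_{d\ge1}d\,f_d^2h_d\le p$, because the term $d=1$ equals $p^2$. In the Gaussian case, this sum equals $\E\sigma'(\xi)^2=\E\sigma'(\xi)=p$.

In the semicircular case, let $\Delta f(z,z')=(f(z)-f(z'))/(z-z')$. The recurrence $zP_d=P_{d+1}+P_{d-1}$ gives
\[
\Delta P_d(z,z')=\sum_{i+j=d-1}P_i(z)P_j(z').
\]
Approximate $\sigma$ uniformly on $[-2,2]$ by polynomials with uniformly bounded derivatives. Dominated convergence shows that the coefficient of $P_i(z)P_j(z')$ in $\Delta\sigma$ is $f_{i+j+1}$. Let $\xi'$ be an independent copy of $\xi$. Since $0\le\Delta\sigma\le1$, Parseval's identity gives
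\[
\sum_{d\ge1}d\,f_d^2=\E\,\Delta\sigma(\xi,\xi')^2\le\E\,\Delta\sigma(\xi,\xi')=f_1=p .
\]
This completes the proof. \hfill$\blacksquare$

\subsection{Proof of Proposition~\ref{prop:approx}: Approximate Certificate}\label{pf:approx}

Let $\sigma_D$ be the truncation of \eqref{eq:expand} at degree $D$. Choose $D\ge2$ so that $\E(\sigma-\sigma_D)(\xi)^2\le\epsilon^2/4$. Define $a_D>0$ and a polynomial $\Psi$ by
\begin{align*}
a_D^2&=pq-\sum_{d=2}^Df_d^2h_d,\\
\Psi(r)&=\frac1{pq}\Big(a_D^2+\sum_{d=2}^Df_d^2h_dr^d\Big).
\end{align*}
By \eqref{eq:scalar}, $a_D\ge a$, and by construction $\Psi(1)=1$. The function $\sigma$ is not a polynomial on the support of $\xi$, so infinitely many $f_d$ are nonzero. Thus \eqref{eq:scalar} gives $\lambda:=\Psi'(1)<1$. Since $1-r^d\le d(1-r)$ on $[-1,1]$,
\begin{equation}\label{eq:contract}
1-\Psi(r)\le\lambda(1-r),\qquad|r|\le1 .
\end{equation}

\emph{The iteration.} Start from $X^{(0)}=X_\bullet$. Given the tree sum $X^{(j)}=\sum_Tc_TX_T$, define
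\begin{align*}
V^{(j)}&=a_DV_\bullet+\sum_{d=2}^Df_d\sum_{T_1,\dots,T_d}c_{T_1}\cdots c_{T_d}V_{[T_1,\dots,T_d]},\\
X^{(j+1)}&=MV^{(j)}/\sqrt{pq}.
\end{align*}
The new coefficients are again invariant under mirror reflection. So $V^{(j)}$ is self-adjoint and $X^{(j+1)}$ is a tree sum. By Lemma~\ref{lem:mask},
\begin{equation}\label{eq:V}
V^{(j)}\simeq a_Du+\sum_{d=2}^Df_d\,(X^{(j)})^{\diamond d}.
\end{equation}
The disjoint powers have mean zero, so they are orthogonal to the deterministic element $u$. Lemma~\ref{lem:mask} and \eqref{eq:cov} therefore give
\begin{equation}\label{eq:se}
\ip{X^{(i+1)}}{X^{(j+1)}}=\Psi\big(\ip{X^{(i)}}{X^{(j)}}\big)+o(1).
\end{equation}

We have $\ip{X^{(0)}}{X^{(0)}}=1-1/n$. By induction, $\ip{X^{(j)}}{X^{(j)}}\to1$ for every $j$. Put
\[
\gamma_j=\limsup_n\E\norm{X^{(j+1)}-X^{(j)}}_2^2 .
\]
Then $\gamma_0\le4$, and \eqref{eq:contract} and \eqref{eq:se} give $\gamma_{j+1}\le\lambda\gamma_j$. Fix $j$ with $\gamma_j\le\epsilon^2/4$.

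\emph{The certificate.} Define
\[
x=\mu_0+\frac1q\mathbf 1_AV^{(j)},\qquad z=\sigma(X^{(j)})+a_Du,
\]
where $\mathbf 1_A$ multiplies coefficientwise. Then $x$ is self-adjoint, it is supported on $A\cup\{e\}$, and $\tau(x)=\mu_0$. Since $\sigma\ge0$, we have $z\succeq au$.

For $g\ne e$ we have $\mathbf 1_A(g)/q=1+\sqrt{p/q}\,m_g$. Together with $V^{(j)}(e)=0$, this gives
\[
x=\mu_0+V^{(j)}+pX^{(j+1)}.
\]
Now use \eqref{eq:V}, \eqref{eq:poly} and $\mu_1=p$. We obtain
\[
x-z\simeq(\sigma_D-\sigma)(X^{(j)})+p\,\big(X^{(j+1)}-X^{(j)}\big).
\]
By \eqref{eq:law} and the choice of $D$, the first term has limiting root mean square norm at most $\epsilon/2$. The same bound holds for the second term by the choice of $j$. The triangle inequality finishes the proof. \hfill$\blacksquare$

\subsection{Proof of Lemma~\ref{lem:dom}: Domination}\label{pf:dom}

Assume $y\ne0$. Let $w(B)$ be the element of least norm among the self-adjoint $w\succeq y$ supported on $B\cup\{e\}$. This set is closed and convex, and it contains large multiples of $e$. It suffices to construct one member of it with the required bound, and we may use extra randomness to do so.

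For $k\ge1$, put $\delta_k=2^{-k}\delta$ and $\epsilon_k=4^{1-k}\norm y_2$. Since $\sum_k\delta_k=\delta$, we can couple $B$ with independent random sets $B_k\subseteq B$ of densities $\delta_k$. Starting from $y_1=y$, we construct self-adjoint elements $y_k$ that depend only on $B_1,\dots,B_{k-1}$ and satisfy $\norm{y_k}_2\le\epsilon_k$.

Given $y_k$, set $w_k(e)=y_k(e)$ and $w_k(g)=y_k(g)\mathbf 1_{B_k}(g)/\delta_k$ for $g\ne e$. Then $\E\norm{w_k}_2^2\le\epsilon_k^2/\delta_k$. Write
\[
N_k=y_k-w_k=\sum_i\zeta_ib_i .
\]
Here $i$ runs over the classes, $b_i$ is the restriction of $y_k$ to the class $i$, and $\zeta_i=1-\mathbf 1_{\{i\subseteq B_k\}}/\delta_k$. Given $y_k$, the $\zeta_i$ are independent and centered. They satisfy $\E\zeta_i^2\le\delta_k^{-1}$ and $\E\zeta_i^4\le\delta_k^{-3}$.

Each $b_i$ is self-adjoint and is supported on at most two elements, so its operator norm is at most $\sqrt2\norm{b_i}_2$. Hence both $\tau(b_i^2b_j^2)$ and $|\tau(b_ib_jb_ib_j)|$ are at most
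\[
\norm{b_ib_j}_2^2\le2\norm{b_i}_2^2\norm{b_j}_2^2 .
\]
Summing over the three ways to pair four indices gives
\begin{equation}\label{eq:fourth}
\E\,\tau(N_k^4)\le6\,\delta_k^{-3}\epsilon_k^4 .
\end{equation}

Define
\[
\theta_k=\tau(N_k^4)^{1/2}/\epsilon_k,\qquad y_{k+1}=(N_k-\theta_k)_+ .
\]
If $N_k=0$, then $y_{k+1}=0$. Otherwise, the scalar inequality $(z-\theta)_+\le z^2/(4\theta)$ gives
\[
\norm{y_{k+1}}_2\le\frac{\tau(N_k^4)^{1/2}}{4\theta_k}=\epsilon_{k+1}.
\]
In both cases,
\begin{equation}\label{eq:tele}
y_k=w_k+N_k\preceq w_k+\theta_k+y_{k+1}.
\end{equation}

By \eqref{eq:fourth}, $\E\theta_k^2\le6\delta_k^{-3}\epsilon_k^2$. Therefore
\begin{align*}
\sum_k\big(\E\norm{w_k+\theta_k}_2^2\big)^{1/2}
&\le(1+\sqrt6)\sum_k\epsilon_k\delta_k^{-3/2}\\
&=\frac{4(1+\sqrt6)}{\sqrt2-1}\,\delta^{-3/2}\norm y_2,
\end{align*}
and the numerical factor is less than $34$. So the series $w=\sum_k(w_k+\theta_k)$ converges almost surely and obeys the required norm bound. It is self-adjoint and supported on $B\cup\{e\}$. Summing \eqref{eq:tele} over $k$ and using $y_k\to0$ gives $w\succeq y$. \hfill$\blacksquare$

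\begin{thebibliography}{99}

\bibitem{lovasz} L.~Lov\'asz, ``On the Shannon capacity of a graph,'' \emph{IEEE Trans. Inf. Theory}, vol.~25, pp.~1--7, 1979.

\bibitem{circ} A.~S. Bandeira, J.~B{\l}asiok, D.~Dmitriev, U.~Faure, A.~Kireeva, and D.~Kunisky, ``The Lov\'asz number of random circulant graphs,'' arXiv:2502.16227, 2025.

\bibitem{open} A.~S. Bandeira \emph{et al.}, ``Randomstrasse101: Open problems of 2025,'' preprint, 2026.

\bibitem{DL} O.~Dhifallah and Y.~M. Lu, ``A precise performance analysis of learning with random features,'' arXiv:2008.11904, 2020.

\bibitem{MR} M.~Matolcsi and I.~Z. Ruzsa, ``Difference sets and positive exponential sums I. General properties,'' \emph{J. Fourier Anal. Appl.}, vol.~20, 2014.

\bibitem{juhasz} F.~Juh\'asz, ``The asymptotic behaviour of Lov\'asz' $\vartheta$ function for random graphs,'' \emph{Combinatorica}, vol.~2, 1982.

\bibitem{PX} A.~Potechin and J.~Xu, ``Sharp Lov\'asz-theta bounds on random graphs,'' arXiv:2609.30064, 2026.

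\bibitem{goldt} S.~Goldt, M.~M\'ezard, F.~Krzakala, and L.~Zdeborov\'a, ``Modeling the influence of data structure on learning in neural networks: The hidden manifold model,'' \emph{Phys. Rev. X}, vol.~10, 2020.

\bibitem{HL} H.~Hu and Y.~M. Lu, ``Universality laws for high-dimensional learning with random features,'' \emph{IEEE Trans. Inf. Theory}, vol.~69, 2023.

\bibitem{MW} T.~Misiakiewicz and G.~G. Wen, ``The sharp SAT/UNSAT phase transition in random ellipsoid fitting,'' arXiv:2608.10184, 2026.

\bibitem{KS} F.~Koehler and Y.~Sohn, ``Universality and sharp thresholds for ellipsoid fitting,'' arXiv:2608.27372, 2026.

\bibitem{MP} J.~Ma and L.~Ping, ``Orthogonal AMP,'' \emph{IEEE Access}, vol.~5, 2017.

\bibitem{DLS} R.~Dudeja, Y.~M. Lu, and S.~Sen, ``Universality of approximate message passing with semirandom matrices,'' \emph{Ann. Probab.}, vol.~51, 2023.

\bibitem{BLM} M.~Bayati, M.~Lelarge, and A.~Montanari, ``Universality in polytope phase transitions and message passing algorithms,'' \emph{Ann. Appl. Probab.}, vol.~25, 2015.

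\bibitem{JP} C.~Jones and L.~Pesenti, ``Fourier analysis of iterative algorithms,'' preprint, 2024.

\bibitem{NP} D.~Nualart and G.~Peccati, ``Central limit theorems for sequences of multiple stochastic integrals,'' \emph{Ann. Probab.}, vol.~33, 2005.

\bibitem{dLKK} K.~de Leeuw, J.-P. Kahane, and Y.~Katznelson, ``Sur les coefficients de Fourier des fonctions continues,'' \emph{C. R. Acad. Sci. Paris}, vol.~285, 1977.

\bibitem{HM} U.~Haagerup and M.~Musat, ``On the best constants in noncommutative Khintchine-type inequalities,'' \emph{J. Funct. Anal.}, vol.~250, 2007.

\bibitem{gross} D.~Gross, ``Recovering low-rank matrices from few coefficients in any basis,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, 2011.

\bibitem{janson} S.~Janson, \emph{Gaussian Hilbert Spaces}. Cambridge Univ. Press, 1997.

\bibitem{SCV} M.~de Sainte-Catherine and G.~Viennot, ``Combinatorial interpretation of integrals of products of Hermite, Laguerre and Tchebycheff polynomials,'' in \emph{Lecture Notes in Math.}, vol.~1171. Springer, 1985.

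\bibitem{oxley} J.~Oxley, \emph{Matroid Theory}, 2nd ed. Oxford Univ. Press, 2011.

\bibitem{isaacs} I.~M. Isaacs, \emph{Character Theory of Finite Groups}. Academic Press, 1976.

\end{thebibliography}

\end{document}
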